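\documentclass[a4paper,reqno,11pt]{article}
\usepackage[margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}
\def\e{\mathrm e}\def\i{\mathrm i}\def\d{\mathrm d}\def\1{\mathbf 1}
\def\E{\mathcal E}\def\D{\mathcal D}\def\M{\mathcal M}
\def\F{\mathcal F}\def\P{\mathcal P}\def\K{\mathcal K}
\def\Id{\mathrm{Id}}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diag}{diag}\DeclareMathOperator{\ad}{ad}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}
\title{Large gap asymptotics for deformed sine kernel determinants\\ on several intervals}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
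We find the leading large gap asymptotics of deformed sine kernel determinants on any finite union of intervals. The result covers free fermions in a ground state with an arbitrary number of Fermi points, and free fermions at low temperature. On $n$ intervals, the decay rate is the value of an obstacle problem for $n\times n$ symmetric matrix fields which commute with their derivatives. We deduce a large deviation principle for fermions with a disconnected Fermi sea, and the limiting distribution of the eigenvalues exponentially close to $1$ for time and band limiting on two unions of intervals.
\end{abstract}

\section{Introduction}

\paragraph{Context.}
Consider free fermions on the line, with the momentum $x$ occupied with probability $w(x)$. Their positions form the determinantal point process with kernel
\[
\mathrm K_w^{\sin}(p,q)=\int_\R\e^{2\pi\i(p-q)x}w(x)\,\d x .
\]
The indicator function of an interval gives the sine process, and a Fermi weight gives its finite temperature deformation \cite{DDMS}. A dispersion relation with several wells gives, at zero temperature, the weight $w=\chi_\Gamma$ with a disconnected Fermi sea $\Gamma$. Let
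\[
I=[a_1,b_1]\cup\dots\cup[a_n,b_n],\qquad a_1<b_1<\dots<a_n<b_n .
\]
The probability that $\frac{s}{2\pi}I$ contains no particle is
\begin{equation}\label{eq:F}
F_w(s;I)=\det\left(1-\mathcal K^{\sin}_w\big|_{\frac{s}{2\pi}I}\right).
\end{equation}
For $n=1$, Claeys and Tarricone \cite{CT}, extending the work of Its, Izergin, Korepin, and Slavnov \cite{IIKS}, related \eqref{eq:F} to a $2\times2$ Riemann--Hilbert (RH) problem, an integro-differential Painlev\'e equation and an integrable PDE. One of the main purposes of such structures is to find the behavior of the determinant for large gaps.

\paragraph{The sine kernel determinant.}
If $I$ and $\Gamma$ are both intervals, then
\begin{equation}\label{eq:Dyson}
\log F_{\chi_\Gamma}(s;I)\sim-\tfrac1{32}|I|^2|\Gamma|^2s^2,\qquad s\to\infty,
\end{equation}
as predicted by Dyson \cite{Dyson} and proved by Widom \cite{W94}. If only one of the two sets is an interval, the coefficient of $s^2$ is given by hyperelliptic integrals. This is due to Widom \cite{W95} and Deift, Its, and Zhou \cite{DIZ}; see \cite{FK} for finer results.

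\paragraph{Deformed sine kernel determinants.}
For the Fermi weight and $n=1$, Xu \cite{Xu} obtained large gap asymptotics at low temperature and found a third order phase transition. Spherical holes in higher dimension are treated by Coulomb gas methods in \cite{DLS}. When $I$ and $\Gamma$ are both disconnected, Landau and Widom \cite{LW} described the eigenvalues of the operator in \eqref{eq:F} which stay away from $0$ and $1$. However, the leading behavior of the determinant depends on the eigenvalues exponentially close to $1$.

The known large gap results on the line rest on the fact that a Slater determinant with consecutive frequencies is a Vandermonde determinant. This leads to a log-gas and to a scalar equilibrium problem. If both sets are disconnected, the Slater determinant is an alternating sum with large cancellations, and the RH problem has size $2n\times2n$. To our knowledge, even the existence of $\lim s^{-2}\log F_{\chi_\Gamma}(s;I)$ was unknown in this case.

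\paragraph{Objectives.}
We determine the limit of $s^{-2}\log F_w(s;I)$ for every $n$ and for general weights of the form $w=1-\e^{-2sV}$. We allow $V=+\infty$, which corresponds to $w=1$. There is no smallness, symmetry or separation assumption on $I$ or $V$.

\section{Statement of results}

\paragraph{The variational problem.}
A \emph{potential} is a function $V:\R\to(-\infty,+\infty]$ which is bounded below, vanishes outside a compact set, and is continuous except at finitely many points. Let $\1=(1,\dots,1)^\top\in\R^n$ and
\[
A_0(x,y)=\begin{cases}-y\diag(a_1,\dots,a_n),&y\ge0,\\-y\diag(b_1,\dots,b_n),&y\le0.\end{cases}
\]
A map $A$ from $\R^2$ to the real symmetric $n\times n$ matrices is \emph{admissible} for $V$ if:
\begin{itemize}
\item[(1)] $A-A_0$ is bounded, compactly supported, and in the Sobolev space $W^{1,2}$;
\item[(2)] $[A,\partial_xA]=[A,\partial_yA]=0$ almost everywhere;
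\item[(3)] for almost every $x$, the vector $\1$ is in the span of the eigenvectors of $A(x,0)$ with eigenvalues $\le V(x)$.
\end{itemize}
With $|\cdot|$ the Hilbert--Schmidt norm, we define
\begin{equation}\label{eq:E}
\E(I,V)=\sup_{A\text{ admissible}}\ \frac1{2\pi}\iint_{\R^2}\left(|\nabla A_0|^2-|\nabla A|^2\right)\d x\,\d y .
\end{equation}

\paragraph{Large gap asymptotics.}
\begin{theorem}\label{thm:main}
Let $I$ be a finite union of compact intervals, let $V$ be a potential, and let $w_s=1-\e^{-2sV}$. Then $\E(I,V)$ is finite, and
\[
\lim_{s\to\infty}s^{-2}\log F_{w_s}(s;I)=-\E(I,V).
\]
\end{theorem}

\begin{corollary}\label{cor:gap}
\begin{itemize}
\item[(i)] Let $\Gamma$ be a finite union of compact intervals, and write $\E(I,\Gamma)$ for \eqref{eq:E} with $V=+\infty$ on $\Gamma$ and $V=0$ elsewhere. Then
\[
\log F_{\chi_\Gamma}(s;I)\sim-\E(I,\Gamma)s^2,\qquad\text{and}\qquad \E(I,\Gamma)=\E(\Gamma,I)>0 .
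\]
\item[(ii)] Let $\varepsilon:\R\to\R$ be continuous with $\liminf_{|x|\to\infty}\varepsilon(x)/|x|>0$. For the Fermi weight $w_s=(1+\e^{2s\varepsilon})^{-1}$, we have
\[
\lim_{s\to\infty}s^{-2}\log F_{w_s}(s;I)=-\E\left(I,\max(-\varepsilon,0)\right).
\]
\end{itemize}
\end{corollary}

\begin{remark}
For $n=1$, condition (2) is void, and \eqref{eq:E} is the obstacle problem of logarithmic potential theory. For $I=\Gamma=[-1,1]$, the supremum is approached by cutting off $A=|\mathrm{Im}\sqrt{(x+\i y)^2-1}|$. Its value is $1/2$, in agreement with \eqref{eq:Dyson}.
\end{remark}

\begin{remark}
Condition (2) says that the eigenspaces of $A$ can change only where eigenvalues collide. Diagonal fields give the lower bound $\sum_j\E([a_j,b_j],V)$, which treats the intervals as independent. This bound is not sharp in general, as one sees from \eqref{eq:Dyson} by letting two intervals merge.

If $\Gamma$ has $m$ components, the identity $\E(I,\Gamma)=\E(\Gamma,I)$ equates an $n\times n$ problem with an $m\times m$ problem. For $m=1$, it shows that \eqref{eq:E} equals the constant found in \cite{W95,DIZ}.
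\end{remark}

\paragraph{Eigenvalues.}
The next result extends to several intervals the leading order of Slepian's asymptotics for the prolate spheroidal eigenvalues \cite{Slepian}.

\begin{corollary}\label{cor:eig}
Let $\lambda_k(s)$ be the eigenvalues of the operator in \eqref{eq:F} with $w=\chi_\Gamma$. For all but countably many $t>0$,
\[
\lim_{s\to\infty}\frac1s\,\#\{k:1-\lambda_k(s)<\e^{-2st}\}=\frac12\,\frac{\d}{\d t}\E(I,t\chi_\Gamma).
\]
\end{corollary}

\paragraph{Large deviations.}
We can also regard $I$ as the Fermi sea. Let $\{x_k\}$ be the determinantal point process with kernel $\frac1{2\pi}\int_{sI}\e^{\i p(x-x')}\d p$, and let $\mu_s=s^{-1}\sum_k\delta_{x_k}$.

\begin{theorem}\label{thm:ldp}
The measures $\mu_s$ satisfy a large deviation principle in the vague topology, with speed $s^2$ and good rate function
\[
\mathcal I(\mu)=\sup_{V\in C_c(\R)}\Big(\E(I,V)-2\int V\d\mu\Big).
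\]
Moreover, if $V\in C_c(\R)$, if $\psi$ is a compactly supported Lipschitz function on $\R^2$, and if $\psi_0=\psi(\cdot,0)$, then
\begin{equation}\label{eq:C11}
0\le2\E(I,V)-\E(I,V+\psi_0)-\E(I,V-\psi_0)\le\frac n\pi\iint|\nabla\psi|^2 .
\end{equation}
\end{theorem}

\begin{remark}
By \eqref{eq:C11}, $t\mapsto\E(I,tV)$ has a Lipschitz derivative when $V$ is Lipschitz. For a smooth $\varepsilon$ in Corollary \ref{cor:gap}(ii), there is therefore no first order phase transition in the temperature, whatever the number of intervals. All our results concern the leading order. We do not obtain the subleading terms, nor an expression for $\E(I,\Gamma)$ in terms of periods when $m,n\ge2$.
\end{remark}

\paragraph{Methodology and outline.}
In Section \ref{sec:prelim}, we replace \eqref{eq:F} by a block Toeplitz determinant with a symbol of rank one. In Section \ref{sec:don}, we bound this determinant on both sides by Donaldson's functional of a Hermitian metric on a vector bundle. The functional is convex, and on real metrics it equals the Dirichlet energy. In Section \ref{sec:harm}, we minimize the Dirichlet energy and show that the minimizer is almost a critical point of Donaldson's functional. Section \ref{sec:proof} combines these facts.

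For line bundles, the link between Gram determinants and energy functionals is due to Berman and Boucksom \cite{BB}, and Berman \cite{Berman} used it to obtain large deviations. Proposition \ref{prop:szego} is a variant of formulas in \cite{W74,BW}, and the averaging argument in Proposition \ref{prop:bergman} follows \cite{D05}. The second step of Proposition \ref{prop:flat} adapts estimates of Simpson \cite{S90} and Mochizuki \cite{Moch}. Fields satisfying (2) can be viewed as maps into a Euclidean building; such maps were related to WKB problems in \cite{KNPS}.

\section{Preliminaries on the Fredholm determinants}\label{sec:prelim}

\subsection{Perturbations of low rank}
Let $P$ be the orthogonal projection on $L^2(\R)$ with kernel
\begin{equation}\label{eq:P}
P(x,x')=\frac1{2\pi}\int_{sI}\e^{\i pt}\d p=\sum_{j=1}^n\frac{\e^{\i sb_jt}-\e^{\i sa_jt}}{2\pi\i t},\qquad t=x-x'.
\end{equation}
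Write $G(\sigma)$ for the operator $P\sigma P$ on the range of $P$. For real integrable $w$, a Fourier transform gives $F_w(s;I)=\det G(1-w)$. We abbreviate $F(V)=\det G(\e^{-2sV})$. This quantity decreases when $V$ increases.

We say that $Z$ has \emph{essential rank} at most $r$ if it is the sum of an operator of rank at most $r$ and an operator of trace norm at most $1$. The singular values of $Z$ after the $r$-th then have sum at most $1$. Hence
\begin{equation}\label{eq:rank}
|\det(1+Z)|\le\e\,(1+\|Z\|)^r,\qquad\text{and}\qquad\det(1+Z)\le\e\,\kappa^r\quad\text{if }0\le1+Z\le\kappa,\ \kappa\ge1 .
\end{equation}

\begin{proposition}\label{prop:compare}
Let $C>0$, and let $0\le\sigma,\sigma'\le\e^{Cs}$ be functions depending on $s$, with $1-\sigma$ and $1-\sigma'$ integrable and $G(\sigma)\ge\e^{-Cs}$. The following hold for large $s$.
\begin{itemize}
\item[(i)] If $G(\sigma')\le\kappa G(\sigma)$ with $\kappa\ge1$, and $\int_{|x|>R}|\sigma-\sigma'|\le\e^{-2Cs}$, then
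\[
\log\det G(\sigma')\le\log\det G(\sigma)+C's\log\kappa+1,\qquad C'=C'(C,R,I).
\]
\item[(ii)] If $\sigma=\sigma'$ outside $m$ intervals of length $\delta$, then $\log\det G(\sigma')\le\log\det G(\sigma)+\eta s^2$, where $\eta=\eta(\delta,m,C,I)\to0$ as $\delta\to0$.
\end{itemize}
\end{proposition}
\begin{proof}
Let $E$ be an interval of length $\delta$ with center $x_0$. Truncate the Taylor series of $\e^{\i p(x-x_0)}$ after $k$ terms. This approximates $\chi_EP$ by an operator of rank at most $k$, with Hilbert--Schmidt error at most $c\sqrt{\delta s}\,(c\delta s/k)^k$, where $c=c(I)$. The error is below $\e^{-3Cs}$ for some $k=O(s)$, and we can take $k/s$ as small as we like if $\delta$ is small.

Apply this to $Z=G(\sigma)^{-1/2}G(\sigma'-\sigma)G(\sigma)^{-1/2}$, and recall that $\|G(g)\|_1\le s|I|\,\|g\|_{L^1}$. In case (i), $Z$ has essential rank $O(s)$. In case (ii), its essential rank is an arbitrarily small multiple of $s$ for small $\delta$, and $1+Z\le\e^{2Cs}$. Both claims follow from \eqref{eq:rank}.
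\end{proof}

\subsection{Expression in terms of block Toeplitz determinants}
Until the end of Section \ref{sec:smooth}, we assume that $V$ is smooth, supported in $[-R,R]$, and bounded by $M$. We fix a large period $T$ and then let $s\to\infty$. Inequalities are understood for $s\ge s_0(T)$. \emph{The constants $c,C>0$ depend only on $I$ and $V$, while $O(\cdot)$ and $o(\cdot)$ may also depend on $T$.}

Put $\omega=2\pi/T$, and choose $\alpha_j,\beta_j\in\omega\Z$ within distance $\omega$ of $sa_j,sb_j$. Let $\P$ be the space of $T$-periodic functions $f=(f_1,\dots,f_n)^\top$ such that $f_j$ has frequencies in $[\alpha_j,\beta_j)$. Its dimension $N$ is $O(s)$. For a matrix weight $W$, let $D(W)$ be the determinant of the form $\int f^*Wf\,\d x$ on $\P$, relative to $\int f^*f\,\d x$. Integrals are over one period. With $V$ extended periodically, we set
\[
F_T(V)=D\left(\e^{-2sV}\1\1^*\right).
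\]

\begin{proposition}\label{prop:period}
We have $|\log F(V)-\log F_T(V)|\le Cs^2/\log T$.
\end{proposition}
\begin{proof}
The frequency sets are disjoint, so $f\mapsto\1^*f$ is an isometry from $\P$ onto a space of scalar functions. The projection onto this space has kernel
\[
P_T(x,x')=\sum_j\frac{\e^{\i\beta_jt}-\e^{\i\alpha_jt}}{T(\e^{\i\omega t}-1)} .
\]
Let $Q,Q_T$ be the compressions of $P,P_T$ to $L^2(-R,R)$, and let $w=1-\e^{-2sV}$. Then $F(V)=\det(1-wQ)$ and $F_T(V)=\det(1-wQ_T)$. Since $(1-wP)^{-1}=1+wP\,G(\e^{-2sV})^{-1}P$, we have $\|(1-wQ)^{-1}\|\le\e^{Cs}$. The same bound holds for $Q_T$.

By \eqref{eq:P}, the kernel of $Q_T-Q$ is a sum of $2n$ terms
\[
\pm\e^{\i spt}\left(\frac{\e^{\i\epsilon t}}{T(\e^{\i\omega t}-1)}-\frac1{2\pi\i t}\right),\qquad p\in\partial I,\quad|\epsilon|\le\omega .
\]
The bracket is holomorphic and bounded by $C/T$ on $|t|\le T/2$. The kernel $(x-x')^l$ has trace norm at most $(2R)^{l+1}$ on $L^2(-R,R)$. Truncating the Taylor series of the brackets, we write $Q_T-Q$ as an operator of rank at most $2nk$ plus an operator of trace norm at most $C(4R/T)^k$.

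Thus $(1-wQ)^{-1}w(Q-Q_T)$ has norm at most $\e^{Cs}$ and essential rank at most $Cs/\log T$. We apply \eqref{eq:rank}, and then exchange the roles of $Q$ and $Q_T$.
\end{proof}

\section{Characterization by Donaldson's functional}\label{sec:don}

\subsection{Maps into positive matrices}
We give the positive definite Hermitian $n\times n$ matrices the Riemannian metric in which $\dot H$ has squared length $\tr\xi^2$, where $\xi=\dot HH^{-1}$. This manifold is complete, simply connected and nonpositively curved, and its geodesics are the curves $\e^{t\xi}H$. At the point $H$, we write $Z^\dagger=HZ^*H^{-1}$ and $|Z|^2=\tr ZZ^\dagger$. The function
\[
\ell(H)=\log\left(\1^*H\1/n\right)
\]
is convex along geodesics, being the logarithm of a positive combination of exponentials.

All maps $H(x,y)$ below are locally in $W^{1,2}$, and $H^{\pm1}$ are locally bounded. We set
\[
X=\partial_xH\,H^{-1},\qquad Y=\partial_yH\,H^{-1},\qquad|\d H|^2=|X|^2+|Y|^2 .
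\]
Given two maps $H^0,H^1$, let $H^t=\e^{t\xi}H^0$ be the geodesic between them, and let $\rho=\dist(H^0,H^1)=|\xi|$. The curvature tensor is $-\frac14[[\cdot,\cdot],\cdot]$, so the second variation formula gives
\begin{equation}\label{eq:second}
\partial_t^2|\d H^t|^2\ge2|\nabla\rho|^2+\tfrac12|[\xi,Y^t]|^2 .
\end{equation}
If $t$ is replaced by a Lipschitz function $\chi$ with values in $[0,1]$, then, as in \cite{KS},
\begin{equation}\label{eq:cut}
|\d H^\chi|^2+|\d H^{1-\chi}|^2\le|\d H^0|^2+|\d H^1|^2+2\rho|\nabla\chi||\nabla\rho|+2\rho^2|\nabla\chi|^2 .
\end{equation}
Indeed, $\d H^\chi$ is the sum of $\d H^t|_{t=\chi}$ and $\xi\,\d\chi$. The function $|\d H^t|^2$ is convex in $t$, and $\langle\d H^t,\xi\rangle$ is affine in $t$ with slope $\rho\,\d\rho$.

\subsection{The functional}
Let $z=x+\i y$. We compactify the cylinder $\C/T\Z$ to a sphere by adding the points $\pm\i\infty$. Put $\alpha=\diag(\alpha_j)$ and $\beta=\diag(\beta_j)$.

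A map $H$ on the cylinder is a \emph{metric} if $\e^{-\i\alpha z}H\e^{\i\alpha\bar z}$ and its inverse are bounded and in $W^{1,2}$ on the upper hemisphere, and the same holds with $\beta$ on the lower one. These maps are the Hermitian metrics on a fixed holomorphic vector bundle over the sphere. An example is $H_*$, equal to $\e^{-2\alpha y}$ for $y\ge0$ and to $\e^{-2\beta y}$ for $y\le0$. The curvature of a metric is the distribution
\begin{equation}\label{eq:curv}
\F(H)=4\bar\partial(\partial H\,H^{-1})=\partial_xX+\partial_yY-\i[X,Y].
\end{equation}
Near $\pm\i\infty$, it is computed in the frames above.

We use the following result of Donaldson \cite{D85}; see also \cite[Section 5]{S88}. There is a functional $\M$ on metrics, with $\M(H_*)=0$, such that along any path
\begin{equation}\label{eq:dM}
\frac{\d}{\d t}\M(H)=-2\iint\tr\left(\xi\,\F(H)\right),\qquad\xi=\dot HH^{-1}.
\end{equation}
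Along a geodesic, its second derivative is $8\iint|\bar\partial\xi|^2$, so $\M$ is convex. These identities pass from smooth metrics to ours by approximation, since every term is continuous under $W^{1,2}$ convergence with $H^{\pm1}$ uniformly bounded.

Now let $L=T^2$, let $\Omega$ be the part $|y|<L$ of the cylinder, and let $H_0=\e^{2sA_0}$. For a map $H$ on $\Omega$ with $H=H_0$ on $\partial\Omega$, define
\[
\D(H)=\iint_\Omega\left(|\d H|^2-|\d H_0|^2\right).
\]
We extend such a map to a metric by setting $H=H_0(\pm L)H_*(\pm L)^{-1}H_*(y)$ for $\pm y\ge L$. We claim that
\begin{equation}\label{eq:real}
\M(H)=\D(H)+O(1)\qquad\text{if $H$ is real.}
\end{equation}
The derivative of $\D$ along a path is $-2\iint\tr\xi(\partial_xX+\partial_yY)$. Along a path of real maps, $\xi,X,Y$ are simultaneously similar to real symmetric matrices, so $\tr\xi[X,Y]=0$. Thus $\M(H)-\M(H_0)=\D(H)$. The extension of $H_0$ equals $\e^\psi H_*$ with $\psi$ diagonal, $\psi=0$ on $y=0$, and $\nabla\psi=O(1)$ supported in $\overline\Omega$. Hence $\M(H_0)=\iint|\nabla\psi|^2=O(1)$, which proves \eqref{eq:real}.

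\subsection{A Szeg\H o--Widom formula}
Let $B$ be smooth and positive definite on the circle $y=0$. The classical factorization of positive matrix functions \cite{CG}, applied to $\e^{-\i\alpha x}B\e^{\i\alpha x}$ and $\e^{-\i\beta x}B\e^{\i\beta x}$, gives
\[
B=\Theta_+\Theta_+^*=\Theta_-\Theta_-^* .
\]
Here $\e^{-\i\alpha z}\Theta_+$ and $\e^{-\i\beta z}\Theta_-$ are holomorphic and invertible on the upper and lower hemispheres respectively, and smooth up to the circle. Let $B^\flat$ be the metric equal to $\Theta_\pm\Theta_\pm^*$ for $\pm y\ge0$. It depends smoothly on $B$, and
\begin{equation}\label{eq:flatcurv}
\F(B^\flat)=2\i\left(\Theta_+'\Theta_+^{-1}-\Theta_-'\Theta_-^{-1}\right)\delta(y).
\end{equation}

\begin{proposition}\label{prop:szego}
Every metric $H$ satisfies $\log D(H(\cdot,0)^{-1})\le\frac1{8\pi}\M(H)$. Equality holds if $H=B^\flat$, where $B=\sum_af_af_a^*$ is positive definite and all $f_a$ belong to $\P$.
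\end{proposition}
\begin{proof}
Split the $\C^n$-valued $L^2$ space of the circle as $\P_-\oplus\P\oplus\P_+$. The $j$-th component has frequencies $<\alpha_j$ in $\P_-$, and frequencies $\ge\beta_j$ in $\P_+$. Let $B$ be smooth and positive definite, and put $W=B^{-1}$. For a closed subspace $S$, write $B_S$ for the compression of $B$ to $S$, and $B_S^{-1}$ for its inverse extended by zero. The Schur complement formula reads
\begin{equation}\label{eq:schur}
W_S^{-1}=B-B\,B_{S^\perp}^{-1}\,B .
\end{equation}
The block of $B$ between $\P_-$ and $\P_+$ is of Hankel type with smooth symbol, hence trace class. So the determinant
\[
\Delta(B)=\det\left(B_{\P^\perp}\big(B_{\P_-}^{-1}+B_{\P_+}^{-1}\big)\right)
\]
on $\P^\perp$ is defined. It has the form $\det(1-ZZ^*)$ with $\|Z\|<1$. Thus $0<\Delta\le1$, and $\Delta=1$ if that block vanishes.

Along a smooth path of weights, \eqref{eq:schur} and $\dot B=-B\dot WB$ give
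\[
\frac{\d}{\d t}\log\Delta=\tr\left[\big(B_{\P^\perp}^{-1}-B_{\P_-}^{-1}-B_{\P_+}^{-1}\big)\dot B\right]
=\tr\left[\big(W_\P^{-1}-W_{\P\oplus\P_+}^{-1}-W_{\P_-\oplus\P}^{-1}+B\big)\dot W\right].
\]
Also $\frac{\d}{\d t}\log D(W)=\tr(W_\P^{-1}\dot W)$.

Let $\Pi$ be the projection onto nonnegative frequencies. Then $\Theta_+$ maps the range of $\Pi$ onto $\P\oplus\P_+$, and $\Theta_-$ maps the range of $1-\Pi$ onto $\P_-\oplus\P$. Both maps are isometries for the weight $W$. Hence $W_{\P\oplus\P_+}^{-1}=\Theta_+\Pi\Theta_+^*$ and $W_{\P_-\oplus\P}^{-1}=\Theta_-(1-\Pi)\Theta_-^*$, so that
\[
\frac{\d}{\d t}\log\frac{D(W)}{\Delta(B)}=\tr\left[\big(\Theta_+\Pi\Theta_+^*-\Theta_-\Pi\Theta_-^*\big)\dot W\right].
\]
The operator in parentheses has the smooth kernel
\[
\frac{\Theta_+(x)\Theta_+(x')^*-\Theta_-(x)\Theta_-(x')^*}{T(1-\e^{\i\omega(x-x')})},
\]
which equals $\frac{\i}{2\pi}(\Theta_+'\Theta_+^{-1}-\Theta_-'\Theta_-^{-1})B$ on the diagonal. By \eqref{eq:dM} and \eqref{eq:flatcurv}, the trace is $\frac1{8\pi}\frac{\d}{\d t}\M(B^\flat)$. Integrating from $B=\Id$, for which $B^\flat=H_*$, we obtain
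\begin{equation}\label{eq:BO}
\log D(B^{-1})=\tfrac1{8\pi}\M(B^\flat)+\log\Delta(B).
\end{equation}

Suppose that $H$ has the smooth restriction $B$ to the circle. The geodesic from $B^\flat$ to $H$ has $\xi=0$ on the support of $\F(B^\flat)$, so $\M(H)\ge\M(B^\flat)$ by convexity. This proves the inequality for such $H$, and by approximation for all $H$.

Finally, if $B=\sum f_af_a^*$, then $B_{jk}$ has frequencies in $(\alpha_j-\beta_k,\beta_j-\alpha_k)$. The block between $\P_-$ and $\P_+$ then vanishes, and $\Delta(B)=1$.
\end{proof}

\subsection{A lower bound for the determinant}
\begin{proposition}\label{prop:bergman}
Let $0<\epsilon<1$. For large $s$, there is a metric $H'$ such that
\[
\ell(H'(x,0))\le2sV(x),\qquad\dist(H',H_0)\le Cs\ \text{ on }\overline\Omega,\qquad\log F_T(V)\ge\tfrac1{8\pi}\M(H')-\epsilon sN .
\]
\end{proposition}
\begin{proof}
Let $f_1,\dots,f_N$ be a basis of $\P$ which is orthonormal for $\int\e^{-2sV}|\1^*f|^2\d x$. Put $B=\e^{-\epsilon s}\sum_af_af_a^*$ and $H'=B^\flat$.

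This form is within a factor $\e^{2Ms}$ of $\int f^*f\,\d x$, so $\e^{-Cs}\le B\le\e^{Cs}$. The maximum principle for $\e^{-\i\alpha z}\Theta_+$, $\e^{-\i\beta z}\Theta_-$ and their inverses gives $\dist(H',H_*)\le Cs$ everywhere. The second claim follows, because $\dist(H_*,H_0)=O(1)$ on $\overline\Omega$.

We have $\sum_a\int f_a^*B^{-1}f_a\,\d x=nT\e^{\epsilon s}$. The arithmetic-geometric mean inequality gives
\[
D(B^{-1})/F_T(V)\le\left(nT\e^{\epsilon s}/N\right)^N\le\e^{\epsilon sN}.
\]
With the equality case of Proposition \ref{prop:szego}, this is the third claim.

For the first claim, we use a standard device from weighted potential theory \cite{Bloom}. Let $p=\sum_a|\1^*f_a|^2$, so that $\int p\,\e^{-2sV}\d x=N$. Choose a positive trigonometric polynomial $q$ with $|\log q+2V|\le\epsilon/4$. Then $p\,q^{\lfloor s\rfloor}$ is a nonnegative trigonometric polynomial of degree $O(s)$. Its maximum is therefore at most $O(s)$ times its integral. This gives $p\,\e^{-2sV}\le O(s^2)\e^{\epsilon s/2}$, and so $\1^*B\1=\e^{-\epsilon s}p\le\e^{2sV}$ for large $s$.
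\end{proof}

\section{The corresponding harmonic map problem}\label{sec:harm}
For a bounded periodic function $U$, let $\K(U)$ be the set of maps $H\in W^{1,2}(\Omega)$, with $H^{\pm1}$ bounded, such that
\[
H=H_0\ \text{ on }\partial\Omega,\qquad\ell(H(x,0))\le2sU(x)\ \text{ almost everywhere.}
\]
This set is geodesically convex, and $H_0\in\K(0)$.

\subsection{Energy estimates}
\begin{proposition}\label{prop:coercive}
Every $H\in\K(U)$ satisfies
\[
\D(H)\ge cs\int\dist(H(x,0),\Id)\,\d x-Cs^2\|U\|_{L^1}-CsT .
\]
\end{proposition}
\begin{proof}
Let $u_j$ and $v_j$ be the logarithms of the principal minors of $H$ with index sets $\{1,\dots,j\}$ and $\{j+1,\dots,n\}$. Thus $u_0=v_n=0$ and $u_n=v_0=\Lambda:=\log\det H$. The numbers $u_j-u_{j-1}$ are the logarithms of the Cholesky pivots of $H$, and $v_{j-1}-v_j$ are those for the reverse order. Differentiating the Cholesky decomposition shows that $|Y|^2$ dominates both $\sum_j(\partial_y(u_j-u_{j-1}))^2$ and $\sum_j(\partial_y(v_{j-1}-v_j))^2$.

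For $y>0$, use the second bound and the inequality $t^2\ge-4sa_jt-4s^2a_j^2$. For $y<0$, use the first bound and the same inequality with $b_j$. Integrating in $y$, we find
\[
\D(H)\ge4s\int g(H(x,0))\,\d x,\qquad g=\sum_ja_j(v_{j-1}-v_j)-\sum_jb_j(u_j-u_{j-1}).
\]
Put $m=\log\1^*H\1$ and
\[
\gamma_j=u_j+v_j-\Lambda,\qquad\delta_j=u_{j-1}+m+v_j-\Lambda .
\]
These numbers are nonnegative by Fischer's inequality. For $\delta_j$, apply it in the unimodular basis obtained by replacing the $j$-th basis vector by $\1$. Comparing coefficients gives the identity
\begin{equation}\label{eq:calib}
g=\sum_{j=1}^n(b_j-a_j)\delta_j+\sum_{j=1}^{n-1}(a_{j+1}-b_j)\gamma_j-|I|\,m .
\end{equation}

Let $\Sigma=\sum_j(\gamma_j+\delta_j)$, and note that $\gamma_0=\gamma_n=0$. Since $u_j-u_{j-1}-m=\gamma_j-\delta_j$, we have $\Lambda\ge nm-\Sigma$. The Hadamard--Fischer inequality gives
\[
\log H_{jj}\le u_j+v_{j-1}-\Lambda=u_j-u_{j-1}+\gamma_{j-1}\le m+\Sigma .
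\]
So all eigenvalues of $H$ are at most $n\e^{m+\Sigma}$, and their product is at least $\e^{nm-\Sigma}$. Hence $\dist(H,\Id)\le C(\Sigma+|m|+1)$.

On $y=0$ we have $m\le2sU+\log n$, and so $-m\ge|m|-4s|U|-2\log n$. Inserting these bounds in \eqref{eq:calib} completes the proof.
\end{proof}

We next choose a minimizer of $\D$ on $\K(V)$. Take a ball of radius $O(s)$, centered at $\e^{-2Ms}\Id$, which contains $H_0(\Omega)$. The radial retraction onto this ball does not increase $\D$, and it preserves $\K(V)$ because $\ell$ is convex. The direct method therefore gives a minimizer with values in the ball. We replace it by the geodesic midpoint between it and its complex conjugate, which is again a minimizer by \eqref{eq:second}.

For the rest of this section, \emph{$H$ denotes this real minimizer, and $\rho=\dist(H,H_0)$}. We have $\rho=O(s)$. Away from $y=0$, $H$ is an energy minimizing map on a surface. It is therefore smooth up to $\partial\Omega$ \cite{Morrey,SU}, and satisfies $\partial_xX+\partial_yY=0$ there.

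\begin{proposition}\label{prop:min}
With $Y_0=\partial_yH_0\,H_0^{-1}$, we have
\[
\D(H)\le Cs^2,\qquad\int_{\partial\Omega}|Y-Y_0|\,\d x\le\frac{Cs}{\sqrt T},\qquad\liminf_{s\to\infty}\frac{\D(H)}{8\pi s^2}\ge-\E(I,V)-\frac C{\log T}.
\]
\end{proposition}
\begin{proof}
Fix $\psi\in C_c^\infty(\R^2)$ with $\psi(\cdot,0)=V$. The competitor $\e^{2s\psi}H_0$ gives the first bound. Let $H^t$ be the geodesic from $H^0=H_0$ to $H^1=H$. Then $H^{1/2}\in\K(V/2)$, so \eqref{eq:second} and Proposition \ref{prop:coercive} yield
\begin{equation}\label{eq:rho}
\iint|\nabla\rho|^2\le2\D(H)-4\D(H^{1/2})\le Cs^2,\qquad\int\rho(x,0)\,\d x\le Cs .
\end{equation}

For $0<y<L$, both $H$ and $H_0$ are harmonic, so $\rho$ is subharmonic. Hence $h(y)=\int\rho\,\d x$ is convex and nonnegative, and $h(L)=0$. It follows that
\[
L|h'(L)|^2\le\int_0^Lh'(y)^2\,\d y\le CTs^2 .
\]
Since $|h'(L)|=\int_{y=L}|Y-Y_0|\,\d x$ and $L=T^2$, the second bound holds at $y=L$. The boundary $y=-L$ is treated in the same way.

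For the third bound, we first cut $H$ off. By \eqref{eq:rho}, there is a dyadic radius $r\in[\sqrt T,T/4]$ such that the annulus $S=\{r<|z|<2r\}$ satisfies $\iint_S|\nabla\rho|^2\le Cs^2/\log T$. The Poincar\'e inequality gives
\[
\frac1{r^2}\iint_S\rho^2\le C\iint_S|\nabla\rho|^2+C\Big(\frac1r\int_{S\cap\R}\rho\,\d x\Big)^2\le\frac{Cs^2}{\log T}.
\]
Take $\chi=1$ for $|z|\le r$ and $\chi=0$ for $|z|\ge2r$, with $|\nabla\chi|\le1/r$. Then $H^\chi\in\K(V)$ and $H^{1-\chi}\in\K(0)$. By \eqref{eq:cut} and Proposition \ref{prop:coercive},
\begin{equation}\label{eq:cutD}
\D(H^\chi)\le\D(H)+Cs^2/\log T+CsT .
\end{equation}

Write $H^\chi=\e^{2sA_s}$. The fields $A_s$ are real, uniformly bounded in $s$, and equal to $A_0$ for $|z|\ge T/2$. In an eigenbasis of $A_s$, with eigenvalues $\lambda_j$, we have
\begin{equation}\label{eq:sinh}
\frac{|\d H^\chi|^2}{4s^2}=\sum_{j,k}\left(\frac{\sinh s(\lambda_j-\lambda_k)}{s(\lambda_j-\lambda_k)}\right)^2|(\nabla A_s)_{jk}|^2\ge|\nabla A_s|^2+\frac{s^2}3\,|[A_s,\nabla A_s]|^2 .
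\end{equation}
Choose a subsequence which realizes the lower limit, and along which $A_s$ converges to some $A$ weakly in $W^{1,2}$ and almost everywhere, also on $y=0$. By \eqref{eq:sinh}, $[A,\nabla A]=0$.

On $y=0$, Jensen's inequality gives $\1^*\e^{2tA_s}\1\le n\e^{2tV}$ for $0<t\le s$. So $A$ satisfies this inequality for all $t>0$, which is condition (3). Thus $A$, extended by $A_0$ to the plane, is admissible. The third bound now follows from \eqref{eq:cutD}, \eqref{eq:sinh} and weak lower semicontinuity.
\end{proof}

\subsection{Asymptotic flatness}
Away from $y=0$ in $\Omega$, the curvature \eqref{eq:curv} of $H$ equals $-\i[X,Y]$. The energy only bounds its $L^1$ norm by $O(s^2)$. We need a much better estimate.

\begin{proposition}\label{prop:flat}
We have $\iint_\Omega|[X,Y]|=o(s)$.
\end{proposition}
\begin{proof}
\emph{Step 1: a bound in $L^2$.}
Let $\widetilde H$ be the geodesic midpoint of $H(x-h,y)$ and $H(x+h,y)$. On $y=0$, convexity gives $\ell(\widetilde H)\le2sV+Csh^2$. Hence $\e^\psi\widetilde H\in\K(V)$ for the scalar function $\psi=-Csh^2(1-|y|/L)$. Since $H$ is a minimizer,
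\[
\D(H)\le\D(\e^\psi\widetilde H)=\D(\widetilde H)+\iint\left(2\nabla\psi\cdot\nabla\log\det\widetilde H+n|\nabla\psi|^2\right)\le\D(\widetilde H)+O(s^2h^2).
\]
Both translates of $H$ have the same energy as $H$. So $\D(H)-\D(\widetilde H)$ is the integral of the midpoint defect of the convex function $t\mapsto|\d H^t|^2$, taken along the geodesic between the translates.

At every point with $y\ne0$, the velocity of this geodesic is $2hX+o(h)$. By \eqref{eq:second}, the defect is at least $\frac14h^2|[X,Y]|^2+o(h^2)$ there. Letting $h\to0$, Fatou's lemma gives
\begin{equation}\label{eq:L2}
\iint_\Omega|[X,Y]|^2=O(s^2).
\end{equation}
It now suffices to show that $s^{-1}|[X,Y]|\to0$ in measure.

\emph{Step 2: convergence in measure.}
We work in $\Omega\setminus\{y=0\}$. Put $\Phi=\frac12\partial H\,H^{-1}$, so that $\Phi^\dagger=\frac12\bar\partial H\,H^{-1}$ and $[\Phi,\Phi^\dagger]=\frac\i8[X,Y]$. The operators
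\[
\nabla'=\partial-\ad\Phi,\qquad\nabla''=\bar\partial-\ad\Phi^\dagger
\]
define a connection on matrix functions which preserves $|\cdot|$. The harmonic map equation gives $\nabla''\Phi=0$ and $[\nabla'',\nabla']=\ad[\Phi,\Phi^\dagger]$. By the Jacobi identity, every matrix function $Z$ with $\nabla''Z=0$ and $[\Phi,Z]=0$ therefore satisfies
\begin{equation}\label{eq:bochner}
\partial\bar\partial|Z|^2=|\nabla'Z|^2+|[\Phi^\dagger,Z]|^2 .
\end{equation}
In particular $|\Phi|^2$ is subharmonic. The energy bound then shows that $\phi=\Phi/s$ is locally bounded, uniformly in $s$.

Take any sequence $s\to\infty$. The characteristic polynomial of $\phi$ has holomorphic coefficients, because $\nabla''\phi=0$. Along a subsequence, it converges locally uniformly. By \eqref{eq:L2}, we may also assume that $|[\phi,\phi^\dagger]|\to0$ almost everywhere.

Outside a discrete set, every point has a small disk around it on which the limit polynomial has distinct holomorphic roots $p_k(z)$, of constant multiplicities $m_k$. Let $\pi_k$ be the Riesz projection of $\phi$ for a small fixed circle around the values of $p_k$, and put
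\[
\nu=\phi-\sum_kp_k\pi_k .
\]
By Cramer's rule, $|\pi_k|$ and $|\nu|$ are uniformly bounded on the disk. Both $\pi_k$ and $\nu$ commute with $\Phi$ and are annihilated by $\nabla''$.

At almost every point, all limits of $\phi$ in orthonormal frames are normal matrices, with eigenvalues $p_k$. Hence $|\pi_k|^2\to m_k$ and $|\nu|\to0$ almost everywhere. For a test function $\chi\ge0$ on the disk, \eqref{eq:bochner} and dominated convergence give
\[
\iint\chi\,|[\Phi^\dagger,\pi_k]|^2\le\iint(\partial\bar\partial\chi)\left(|\pi_k|^2-m_k\right)\to0,\qquad\iint\chi\,|[\Phi^\dagger,\nu]|^2\le\iint(\partial\bar\partial\chi)|\nu|^2\to0 .
\]
Therefore
\[
s^{-1}[\Phi^\dagger,\Phi]=[\Phi^\dagger,\nu]+\sum_kp_k[\Phi^\dagger,\pi_k]
\]
tends to $0$ in $L^2$, locally on the disk. The disks cover $\Omega$ up to a null set, and the sequence was arbitrary. This proves the convergence in measure.
\end{proof}

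\section{Proofs of the main results}\label{sec:proof}

\subsection{Proof of Theorem \ref{thm:main} for smooth potentials}\label{sec:smooth}
\paragraph{Upper bound.}
Let $A$ be admissible, and take $T$ so large that $A=A_0$ for $|z|\ge T/2$. Put $H=\e^{2sA}$ on $\Omega$. By conditions (2) and (3),
\[
H\in\K(V),\qquad\D(H)=4s^2\iint\left(|\nabla A|^2-|\nabla A_0|^2\right).
\]
Proposition \ref{prop:coercive} bounds the last integral from below, uniformly in $A$. So $\E(I,V)$ is finite.

On $y=0$, the Cauchy--Schwarz inequality gives $\e^{-2sV}\1\1^*\le nH^{-1}$. By Proposition \ref{prop:szego} and \eqref{eq:real},
\[
\log F_T(V)\le\tfrac1{8\pi}\D(H)+O(s).
\]
We apply Proposition \ref{prop:period}, let $s\to\infty$ and then $T\to\infty$, and optimize over $A$. This gives $\limsup s^{-2}\log F(V)\le-\E(I,V)$.

\paragraph{Lower bound.}
Let $H$ be the minimizer of Section \ref{sec:harm}, extended to a metric, and let $H'=\e^\xi H$ be the metric of Proposition \ref{prop:bergman}. Then $|\xi|=O(s)$ on $\Omega$, and $|\xi|\le Cs$ on $\partial\Omega$. Since $\M$ is convex,
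\[
\M(H')\ge\M(H)-2\iint\tr\xi\left(\partial_xX+\partial_yY\right)+2\i\iint_\Omega\tr\xi[X,Y].
\]
The last term is $o(s^2)$ by Proposition \ref{prop:flat}.

In the middle term, write $\xi=\chi\xi+(1-\chi)\xi$, where $\chi=\chi(y)$ is smooth, equal to $1$ near $0$, and supported in $(-L,L)$. The contribution of $\chi\xi$ is
\[
\frac{\d}{\d t}\D(\e^{t\chi\xi}H)\Big|_{t=0}.
\]
On $y=0$, the map $\e^{t\chi\xi}H$ lies on the geodesic from $H$ to $H'$, so it belongs to $\K(V)$ for $0\le t\le1$. This derivative is therefore nonnegative.

The contribution of $(1-\chi)\xi$ comes only from the jump of $Y$ across $\partial\Omega$. This jump has size at most $|Y-Y_0|+O(1)$. By Proposition \ref{prop:min}, the contribution is at most $Cs^2/\sqrt T$ in absolute value.

Together with \eqref{eq:real} and Proposition \ref{prop:bergman}, we have shown that
\[
\log F_T(V)\ge\tfrac1{8\pi}\D(H)-Cs^2/\sqrt T-\epsilon sN-o(s^2).
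\]
Let $s\to\infty$ and then $\epsilon\to0$. Propositions \ref{prop:period} and \ref{prop:min} give
\[
\liminf_{s\to\infty}s^{-2}\log F(V)\ge-\E(I,V)-C/\log T .
\]
It remains to let $T\to\infty$.

\subsection{Proof of Theorem \ref{thm:main} in general}
Suppose first that $V$ is bounded. Choose smooth potentials $V^-\le V\le V^+$ with $V^+-V^-\le\epsilon$ outside intervals of length $\delta$ around the discontinuities of $V$. Their supports and sup norms can be bounded independently of $\epsilon$ and $\delta$.

We pass from $V^+$ to $V^-$ in two steps. First we change the potential outside these intervals, using Proposition \ref{prop:compare}(i) with $\kappa=\e^{2\epsilon s}$. Then we change it inside them, using Proposition \ref{prop:compare}(ii). By the smooth case, $\E(I,V^+)-\E(I,V^-)\to0$ as $\epsilon,\delta\to0$. Both $\E(I,V)$ and $-\log F(V)$ are monotone in $V$, so the theorem holds for $V$.

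Now let $V$ be any potential, supported in $[-R,R]$, and put $V_M=\min(V,M)$. By the theorem of Fuchs on the largest prolate eigenvalue \cite{Fuchs}, we have
\begin{equation}\label{eq:fuchs}
G(\e^{-2sV})\ge G\left(\chi_{\R\setminus[-R,R]}\right)\ge\e^{-Cs}
\end{equation}
for some $C$ and large $s$. For $2M\ge C$, it follows that $G(\e^{-2sV})\le G(\e^{-2sV_M})\le2G(\e^{-2sV})$. Proposition \ref{prop:compare}(i) then gives $\log F(V)=\log F(V_M)+O(s)$. Hence $-s^{-2}\log F(V)\to\E(I,V_M)$ for every large $M$. Finally, $\E(I,V)=\sup_M\E(I,V_M)$, because admissible fields are bounded on the real line.\qed

\subsection{Proofs of the corollaries}
The asymptotics in Corollary \ref{cor:gap}(i) are a special case of Theorem \ref{thm:main}. The determinant there is $\det(1-ZZ^*)$, where $Z$ has the kernel $\sqrt{s/2\pi}\,\e^{\i spx}$ on $\Gamma\times I$. It is therefore symmetric in $I$ and $\Gamma$, and it decreases when either set grows. This gives the symmetry of $\E$ and, by \eqref{eq:Dyson}, its positivity.

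For part (ii), put $V=\max(-\varepsilon,0)$. Then $\frac12\e^{-2sV}\le1-w_s\le\e^{-2sV}$. For any $C$, we have $\int_{|x|>R}w_s\le\e^{-2Cs}$ when $R$ and $s$ are large. So Proposition \ref{prop:compare}(i) gives $\log F_{w_s}(s;I)=\log F(V)+O(s)$.

For Corollary \ref{cor:eig}, we use $F(t\chi_\Gamma)=\prod_k(1-\lambda_k+\e^{-2st}\lambda_k)$. For $0\le\lambda<1$,
\[
-\log(1-\lambda+\e^{-2st}\lambda)=\min\left(-\log(1-\lambda),2st\right)+O(\lambda),
\]
and $\sum_k\lambda_k=O(s)$. Writing $\mathcal N_s(t)$ for the number in the corollary, we obtain
\[
\frac2s\int_0^t\mathcal N_s(\tau)\,\d\tau\to\E(I,t\chi_\Gamma).
\]
The left side is concave in $t$. Its derivative therefore converges wherever the concave limit is differentiable.\qed

\subsection{Proof of Theorem \ref{thm:ldp}}
For $V\in C_c(\R)$, we have $\mathbb E\exp(-2s^2\int V\d\mu_s)=F(V)$. By Theorem \ref{thm:main}, the limiting logarithmic moment generating function is $-\E(I,V)$. It is finite and convex, which gives the first inequality in \eqref{eq:C11}.

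If $A$ is admissible for $V$, then $A\pm\psi\,\Id$ is admissible for $V\pm\psi_0$. Moreover
\[
|\nabla(A+\psi\,\Id)|^2+|\nabla(A-\psi\,\Id)|^2=2|\nabla A|^2+2n|\nabla\psi|^2 .
\]
This gives the second inequality in \eqref{eq:C11}.

Replacing $\psi$ by $t\psi$ and letting $t\to0$, we see that $\E(I,\cdot)$ is differentiable in every Lipschitz direction. By Proposition \ref{prop:compare}(i), it is Lipschitz for the sup norm on bounded sets of functions with a common compact support. It is therefore G\^ateaux differentiable on $C_c(\R)$.

Chebyshev's inequality, with $V\le-1$ on $[-k,k]$, gives constants $C_{k,l}$ such that
\[
\mathbb P\left(\mu_s([-k,k])>C_{k,l}\right)\le\e^{-(k+l)s^2}\qquad\text{for all }k,l\in\mathbb N,\ s\ge1 .
\]
So the laws of $\mu_s$ are exponentially tight in the vague topology. An exponentially tight family with a finite, G\^ateaux differentiable limiting logarithmic moment generating function satisfies the large deviation principle, with the Legendre transform as good rate function \cite[Corollary 4.6.14]{DZ}. This completes the proof.\qed

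\end{document}
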